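# Ground State Energy and Fermi Surface of the Dilute Dipolar Fermi Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spinless fermions in three dimensions whose pair interaction has a dipolar tail, at low density in the thermodynamic limit. Hard cores are allowed. Under a condition that excludes binding, we prove that the leading interaction correction to the ground state energy depends only on the tail, and we compute it in closed form. We also determine the momentum distribution of every ground state to second order. In particular, the Fermi sea is deformed into an ellipsoid.

## 1 Introduction

Ultracold magnetic atoms and polar molecules interact through a potential that is anisotropic, partly attractive, and not integrable at infinity. Its effect is visible even in a single-component Fermi gas, where it has been observed to deform the Fermi surface [Aik14, Bis26]. We describe such a gas by

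$$H_N:=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}V_L(x_i-x_j)\qquad\text{on }\textstyle\bigwedge^N L^2(\Lambda),\tag{1.1}$$

where $\Lambda$ is the three-dimensional torus of side $L$. The potential $V_L$ is the periodization of a function $V$ with tail

$$K(x):=-3\,\frac{x\cdot Dx}{|x|^5},\qquad \hat K(p)=4\pi\,\frac{p\cdot Dp}{|p|^2},\tag{1.2}$$

where $D$ is a real symmetric traceless matrix. Dipoles aligned with a unit vector $e$ have $D=2a_d(e\otimes e-\frac13)$, with $a_d$ the dipolar length. We first let $L\to\infty$ with $N/L^3\to\rho$, and then expand for small $k_F:=(6\pi^2\rho)^{1/3}$.

For repulsive short-range potentials the dilute Fermi gas is well understood. With spin $1/2$, the interaction energy of order $\rho^2$ was derived in [LSS05], and the Huang–Yang term of order $\rho^{7/3}$ in [GHNS24, GHNS25]. Belyakov's formula for the momentum distribution [Bel61] was proved for the corresponding trial state in [BGLL26]. Without spin, the interaction energy is only of order $\rho^{8/3}$ [LS24a, LS24b]. For dipolar bosons, see [Tri18].

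For dipolar fermions, Hartree–Fock theory predicts an ellipsoidal Fermi sea and an energy gain of order $\rho^{7/3}$ [MSP08, RB10]. Following Kohn and Luttinger [KL60], Liu and Yin [LY11] argued that the second-order Goldstone term must be added to this gain, and they evaluated it numerically. Krieg, Lange, Bartosch and Kopietz [KLBK15] computed the chemical potential to the same order and obtained an incompatible value. We know of no earlier proof of these predictions for the Hamiltonian (1.1).

In this paper we prove the expansion, find its exact coefficient, and establish the deformation for true ground states. The known lower bounds use the positivity and the finite range of the potential, and they expand around the Fermi ball. None of this is possible here. We expand around the ellipsoid, and we replace positivity by a stability condition, which we apply only to particles of high momentum.

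For the upper bound we use a quasi-bosonic unitary, a second-order Duhamel expansion, and a Laplace representation of the energy denominators, as in [GHNS24, BGLL26]. For the lower bound at low momenta we complete a square with cubic operators and use their anticommutators, as in [Has22, Chr24, CHN24, GHNS25].

**Notation.** Constants $C,c>0$ may depend on $V$, but not on $L$ or $\rho$. All estimates hold for small $\rho$ and for $L$ large depending on $\rho$. We write $\hat f(p)=\int f(x)e^{-ip\cdot x}dx$ and $\Lambda^*=\frac{2\pi}L\mathbb Z^3$. The unit ball is $\mathcal B$. Distances between particles are taken on the torus.

## 2 Main Result

Fix a smooth radial function $0\le\chi\le1$ with $\chi(p)=1$ for $|p|\le1$ and $\chi(p)=0$ for $|p|\ge2$, and define $\mu$ by $\hat\mu=\chi$. Then $K*\mu$ is bounded, and $K*\mu-K$ decays faster than any power. For short-range $f$ let $f_L:=\sum_{z\in\mathbb Z^3}f(\cdot+Lz)$. As in [LY11, KLBK15], we put $\hat K(0):=0$ and

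$$V_L(x):=(V-K*\mu)_L(x)+L^{-3}\sum_{p\in\Lambda^*}\hat K(p)\chi(p)e^{ip\cdot x}.$$

Another choice of $\hat K(0)$ would only add the constant $\hat K(0)N(N-1)/(2L^3)$ to $H_N$. We define $H_N$ by its quadratic form and denote its ground state energy by $E_L(N)$.

**Assumption 2.1.** The potential $V:\mathbb R^3\to\mathbb R\cup\{+\infty\}$ is even, measurable and bounded below. Moreover:

- **(A1)** There is $r_0>0$ such that $|V(x)-K(x)|\le C|x|^{-6}$ for $|x|\ge r_0$.
- **(A2)** There is $\theta\in(0,1)$ such that $V^\theta:=\min\{V,1/\theta\}-\theta\mathbb 1_{|x|\le\theta}$ satisfies
$$\liminf_{L\to\infty}L^{-3}\inf_N\inf\operatorname{spec}\Big(-(1-\theta)\sum_j\Delta_{x_j}+\sum_{i<j}V^\theta_L(x_i-x_j)\Big)\ge0 .$$

Condition (A2) says that the fermions do not bind into clusters or into a liquid, even if the Hamiltonian is lowered slightly. Appendix B verifies it for dipolar hard spheres of diameter $r_0$ with $\|D\|\le c\,r_0$, and for $V=C_6|x|^{-6}+K$ with $\|D\|\le c\,C_6^{1/4}$, where $c$ is universal. The theorem itself needs no smallness of $D$.

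Let $\mathcal D$ be the set of $(k_1,k_2,k_3)\in\mathbb R^9$ with $k_1,k_2\in\mathcal B$ and $k_3,k_4\notin\mathcal B$, where $k_4:=k_1+k_2-k_3$. Define

$$\mathcal A:=\hat K(k_3-k_1)-\hat K(k_3-k_2),\qquad \Delta:=|k_3|^2+|k_4|^2-|k_1|^2-|k_2|^2,$$

$$\beta(\xi):=\frac1{2(2\pi)^6}\int_{\mathcal D}\frac{\mathcal A^2}{\Delta^2}\big(\delta(k_3-\xi)-\delta(k_1-\xi)\big)\,dk_1dk_2dk_3 .\tag{2.1}$$

By Lemma A.1, $\beta\in L^1(\mathbb R^3)$. Finally let $M:=\exp(-k_FD/(6\pi))$, so that $\det M=1$.

**Theorem 2.2 (Main Result).** *Let $V$ satisfy Assumption 2.1, and let $\rho$ be small.*

1. *The ground state energy satisfies*
$$\limsup_{L\to\infty}\left|\frac{E_L(N)}N-\frac35k_F^2+\frac{293+144\log2+36\pi^2}{12600\,\pi^2}\operatorname{tr}(D^2)\,k_F^4\right|\le Ck_F^{4+\frac1{40}} .\tag{2.2}$$

2. *Let $n_L(k)$ be the mean occupation of the momentum $k\in\Lambda^*$ in any ground state, extended to $\mathbb R^3$ as a step function. Then*
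$$\limsup_{L\to\infty}\int_{\mathbb R^3}\big||\xi|^2-1\big|\;\Big|n_L(k_FM^{-1}\xi)-\mathbb 1_{\mathcal B}(\xi)-k_F^2\beta(\xi)\Big|\,d\xi\le Ck_F^{2+\frac1{80}} .\tag{2.3}$$

**Remark 2.3 (The Coefficient).** The constant in (2.2) is the sum of the Hartree–Fock part $1/(90\pi^2)$ and the correlation part $(17+16\log2+4\pi^2)/(1400\pi^2)$. For aligned dipoles of mass $m$, the correction to the energy density is $-1.851\,(\hbar^2/m)\,a_d^2\rho^{7/3}$. The value reported in [LY11] is $1.01$ instead of $1.851$. Formally differentiating (2.2) gives the chemical potential $k_F^2(1-0.208\,u^2)$ with $u=4a_dk_F/(3\pi)$. This agrees with the coefficient $0.21$ in [KLBK15, Eq. (45)].

**Corollary 2.4 (Fermi Surface).** *For every sequence of ground states,*

$$\limsup_{L\to\infty}\frac1N\sum_{k\in\Lambda^*}\big|n_L(k)-\mathbb 1_{|Mk|<k_F}\big|\le Ck_F^{1+\frac1{160}} .$$

*If $D\neq0$ and the ellipsoid is replaced by the ball $|k|<k_F$, then the corresponding lower limit is at least $c\,k_F$.*

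**Remark 2.5 (Resolution).** The corollary locates the Fermi surface with an error much smaller than its deformation. It does not assert a discontinuity of the momentum distribution, which pairing is expected to remove on an exponentially small scale. The exponents in our error terms are not optimized.

### 2.1 Proof of Corollary 2.4

Pass to the variable $\xi=Mk/k_F$. The shell $||\xi|^2-1|\le\eta$ contributes at most $C\eta$, since $0\le n_L\le1$. By (2.3), its complement contributes at most $C\eta^{-1}k_F^{2+1/80}+Ck_F^2\|\beta\|_1$. Choose $\eta=k_F^{1+1/160}$. If $D\ne0$, the symmetric difference of the ellipsoid and the ball has relative volume at least $c\,k_F$, which gives the second claim. ∎

## 3 Notation and Trial State

### 3.1 Scaling and Second Quantization

Set

$$\lambda:=k_F,\qquad\kappa:=\lambda^{-1/40},\qquad\ell:=|\log\lambda| .$$

We dilate space by $\lambda$, divide energies by $\lambda^2$, and call the new side length $L$ again. Then $N/L^3\to\rho_0:=1/(6\pi^2)$, and the potential becomes $V_\lambda:=\lambda^{-2}V(\cdot/\lambda)$. We have to compute the energy per volume up to $O(\lambda^2/\kappa)$.

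Let $a_k$ be the annihilation operators and $a(x):=L^{-3/2}\sum_ke^{ik\cdot x}a_k$. The Hamiltonian is $H=T+W(V_\lambda)$, where

$$T:=\sum_k|k|^2a_k^*a_k,\qquad W(f):=\frac12\iint f_L(x-y)\,a^*(x)a^*(y)a(y)a(x)\,dx\,dy .$$

For a normalized vector $\psi$, we write $\langle X\rangle:=L^{-3}\langle\psi,X\psi\rangle$ for the expectation **per volume**.

Split $V_\lambda=v+w+t$, where

$$v:=(V-K*\mu)_\lambda,\qquad\hat w(p):=\lambda\hat K(p)\big(\chi(\lambda p)-\chi(p/\lambda)\big),\qquad\hat t(p):=\lambda\hat K(p)\chi(p/\lambda).$$

For lower bounds we replace $v$ by $u:=(\min\{V,1/\theta\}-K*\mu)_\lambda\le v$.

Writing the difference of the cutoffs as an integral over scales gives $w=\lambda\int_\lambda^{1/\lambda}s^{-4}f(\cdot/s)\,ds$, with a fixed Schwartz function $f$. Together with (A1), this yields

$$|\hat w(p)|+|p||\nabla\hat w(p)|\le C\lambda,\qquad\int|u(x)||x|^2dx\le C\lambda^3,\qquad|u|+|w|\le C\Phi,\tag{3.1}$$

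where $\Phi(x):=\lambda(\lambda+|x|)^{-3}(1+\lambda|x|)^{-3}$ satisfies $\|\Phi\|_1\le C\lambda\ell$. We also define $\varphi$ by $\hat\varphi(p):=\chi(p/(2\lambda))$. Then $|\hat t|\le C\lambda\hat\varphi$.

### 3.2 Construction of the Trial State

**The particle–hole transformation.** Let $F$ be the largest set of the form $\{k\in\Lambda^*:|Mk|<r\}$ with at most $N$ elements. Then $r\to1$ and $N-|F|=o(L^3)$ as $L\to\infty$. Let $\Omega$ be the Slater determinant filling $F$. It is annihilated by the operators

$$c_k:=a_k\quad(k\notin F),\qquad c_k:=a_{-k}^*\quad(k\in F).$$

The low momenta are $\mathcal K:=\{k\in\Lambda^*:|Mk|\le\kappa\}$. A superscript $<$ on an operator restricts all its momenta to $\mathcal K$. A superscript $>$ restricts all of them to the complement of $\mathcal K$. Put

$$\omega(k):=|Mk|^2-1,\qquad e_k:=|\omega(k)|+\varepsilon .$$

We take $\varepsilon=\lambda^{3/2}$ for the lower bound and $\varepsilon=\lambda^{1/2}$ for the upper bound. Errors will be measured by

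$$H_0:=\sum_{k\in\mathcal K}e_kc_k^*c_k,\qquad\mathcal N:=\sum_{k\in\mathcal K}c_k^*c_k,\qquad\mathcal E:=T+\lambda^{-2}W(\mathbb 1_{|x|\le\theta\lambda}),$$

and we abbreviate $\mathsf h:=\langle H_0\rangle$, $\mathsf n:=\langle\mathcal N\rangle$ and $\mathsf g:=\langle\mathcal E^>\rangle$. We have

$$L^{-3}\sum_{k\in\mathcal K}e_k^{-1}\le C\kappa,\qquad\mathsf n\le\mathsf h/\varepsilon,\qquad\mathsf n\le C\lambda+\mathsf h/\lambda .\tag{3.2}$$

The last bound holds because at most $C\lambda L^3$ modes have $|\omega(k)|\le\lambda$.

**The quasi-bosonic transformation.** Let $\sum^*$ run over $k_1,k_2\in F$ and $k_3,k_4\in\mathcal K\setminus F$ with $k_1+k_2=k_3+k_4$. Define

$$Q_4:=\frac1{2L^3}{\sum}^*\hat w(k_3-k_1)\,a_{k_3}^*a_{k_4}^*a_{k_2}a_{k_1},\qquad B:=\frac1{2L^3}{\sum}^*\frac{\hat w(k_3-k_1)\,a_{k_3}^*a_{k_4}^*a_{k_2}a_{k_1}}{e_{k_1}+e_{k_2}+e_{k_3}+e_{k_4}} .$$

Both operators are quartic in the $c_k^*$. With $S_k:=[c_k,B]$ and $\tilde S_k:=[c_k,Q_4]$,

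$$Q_4=[H_0,B]=\sum_{k\in\mathcal K}e_kc_k^*S_k .\tag{3.3}$$

We set $b_k:=\|S_k\Omega\|^2$ and $E_2:=\sum_ke_kb_k=\langle Q_4\Omega,B\Omega\rangle$.

The trial state is $\psi_1$, where $\psi_s:=e^{s(B^*-B)}\Omega$. It has $|F|$ particles, all with momenta in $\mathcal K$. We adapt it to the core of $V$ in Section 5.4.

## 4 Preliminary Estimates

### 4.1 Estimates for Cubic Operators

Let $\nu\ge1$. A *field* is an operator $L^{-3/2}\sum_qm(q)e^{iq\cdot x}c_q$ or its adjoint, where $|m|\le1$ and $m$ is supported on at most $\nu L^3$ points. A field has norm at most $\sqrt\nu$. A *monomial* of momentum $k$ is an operator

$$L^{-3/2}\int e^{-ik\cdot x}A_1(x)A_2(x)A_3(x)\,dx$$

with three fields in normal order. We write $(XY)_j$ for the sum of the terms with exactly $j$ contractions in the Wick expansion of $XY$.

**Lemma 4.1.** *Every monomial $S$ satisfies $\|S\|\le C\nu$. The same holds with the $a_q$ in place of the $c_q$. If $S,S'$ are monomials of the same momentum whose multipliers are supported in $\mathcal K$, then*

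$$|\langle\psi,(S^*S')_j\psi\rangle|\le C\nu^2\sqrt{\mathsf n}\quad(j=1,2),\qquad\big|\langle\psi,\{S^*,S'\}\psi\rangle-\langle\Omega,\{S^*,S'\}\Omega\rangle\big|\le C\nu^2\sqrt{\mathsf n}.$$

*Proof.* A term with $j\ge1$ contractions has the form

$$\pm L^{-3}\iint G(x-y)\,{:}X(x)Y(y){:}\,dx\,dy,$$

where $X,Y$ are normal-ordered products of $3-j$ fields and $G$ is a plane wave times a product of $j$ contractions. The Fourier coefficients of a contraction are bounded by $1$, and at most $\nu L^3$ of them are nonzero. Hence $\|\hat G\|_\infty\le\nu^{j-1}$. For $j=3$ the term is therefore a constant of size at most $\nu^2$.

Let $j\le2$. If $Y$ contains only creation operators, interchange $X$ and $Y$. We may thus assume that $Y$ ends with an annihilation operator or that $X$ begins with a creation operator. For $j=2$ we then have ${:}XY{:}=XY$. For $j=1$, replacing ${:}XY{:}$ by $XY$ changes the expression by terms of the type $j=2$. No constant appears, since both products have zero vacuum expectation.

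By Plancherel's theorem,

$$\Big|\iint G(x-y)\langle X(x)^*\psi,Y(y)\psi\rangle\Big|\le\|\hat G\|_\infty\Big(\int\|X(x)^*\psi\|^2\Big)^{1/2}\Big(\int\|Y(y)\psi\|^2\Big)^{1/2}.$$

Bounding all fields in norm gives $\nu^2L^3$. Alternatively, one of the two factors has an annihilation field $A$ next to $\psi$, and $\int\|A(x)\psi\|^2dx\le L^3\mathsf n$. This gives $\nu^{3/2}\sqrt{\mathsf n}\,L^3$.

The same estimates apply to $S'S^*$. In $\{S^*,S'\}$ the terms without contractions cancel, because both factors are odd. Finally, $S^*S\le\{S^*,S\}$ yields the norm bound. ∎

Normal ordering with respect to the $c_k$ gives

$$H^<:=\sum_{k\in\mathcal K}(|k|^2-1)a_k^*a_k+W^<(w)=E_F+H_1+Q_4+Q_4^*+Q_{\rm r}.\tag{4.1}$$

Here $E_F$ is a constant, $H_1$ is quadratic, and $Q_{\rm r}$ consists of the quartic terms containing both creation and annihilation operators.

**Lemma 4.2.** *We can write $Q_{\rm r}=\sum_{k\in\mathcal K}(c_k^*R_k+R_k^*c_k)$ with $R_k\Omega=R_k^*\Omega=0$. Each of $R_k$, $\tilde S_k$ and $e_kS_k$ is an integral of monomials of momentum $k$, with $\nu=C\kappa^3$ and multipliers supported in $\mathcal K$, against a measure of total variation at most $C\lambda$.*

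*Proof.* Split $W^<(w)$ into sixteen terms according to which momenta lie in $F$. Define $\sum_kc_k^*R_k$ by factoring the first creation operator out of the normal-ordered terms with three creation operators, and out of one half of those with two. Then $R_k$ consists of terms $c^*c^*c$ and $c^*cc$, so $R_k\Omega=R_k^*\Omega=0$.

In each of $R_k$, $\tilde S_k$ and $S_k$, one of the four momenta is fixed. The coefficient $\hat w(k_3-k_1)=\hat w(k_4-k_2)$ then depends on only one of the other three. It can therefore be absorbed into one multiplier, at the cost of a factor $\|\hat w\|_\infty\le C\lambda$. For $S_k$ we also use

$$\frac{e_k}{e_k+e_{q_1}+e_{q_2}+e_{q_3}}=\int_0^\infty e^{-se_{q_1}}e^{-se_{q_2}}e^{-se_{q_3}}\;e_ke^{-se_k}\,ds,$$

in which $e_ke^{-se_k}ds$ is a probability measure. ∎

### 4.2 The Hartree–Fock Terms

**Lemma 4.3.** *We have*

$$\frac{E_F}{L^3}=-\frac25\rho_0-\frac{\lambda^2\operatorname{tr}D^2}{540\pi^4}+O(\lambda^3),\qquad(1-C\lambda)H_0-2\varepsilon\mathcal N\le H_1\le(1+C\lambda)H_0 .$$

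*Proof.* Since $\hat w(0)=0$, there is no direct term. With $\Sigma_F(k):=-L^{-3}\sum_{q\in F}\hat w(k-q)$,

$$E_F=\sum_{k\in F}\Big(|k|^2-1+\tfrac12\Sigma_F(k)\Big),\qquad H_1=\sum_{k\in\mathcal K}\pm\big(|k|^2-1+\Sigma_F(k)\big)c_k^*c_k,$$

where the minus sign applies to $k\in F$.

Let $\Sigma(k):=-(2\pi)^{-3}\int_{\mathcal B}\hat K(k-q)\,dq$. This function is bounded and Lipschitz, because $\hat K$ is bounded. The function $\zeta:=\mathbb 1_{M^{-1}\mathcal B}-\mathbb 1_{\mathcal B}$ is supported within distance $C\lambda$ of the unit sphere, and $\hat w=\lambda\hat K$ for $2\lambda\le|p|\le1/\lambda$. Hence $|\Sigma_F-\lambda\Sigma|\le C\lambda^2$ on $\mathcal K$.

For $|k|=1$, polar coordinates centred at $k$ give

$$\Sigma(k)=-\frac1{2\pi^2}\int_{\mathbb S^2}\frac83(y\cdot k)_+^3\;y\cdot Dy\;dy=-\frac8{3\pi}\,k\cdot Dk\int_0^1s^3\,\frac{3s^2-1}2\,ds=-\frac{k\cdot Dk}{3\pi}.$$

It follows that $|\Sigma(k)+k\cdot Dk/(3\pi)|\le C||k|^2-1|$ for all $k$. Since $\omega(k)=|k|^2-1-\lambda\,k\cdot Dk/(3\pi)+O(\lambda^2|k|^2)$, we obtain

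$$\big||k|^2-1+\Sigma_F(k)-\omega(k)\big|\le C\lambda|\omega(k)|+C\lambda^2 .$$

Moreover $\pm\omega(k)=|\omega(k)|+o(1)$ as $L\to\infty$, uniformly in $k$. As $\lambda^2\ll\varepsilon$, the bounds on $H_1$ follow.

For $E_F$, note that $\int_{\mathcal B}\Sigma=0$ because $\operatorname{tr}D=0$. The exchange term quadratic in $\zeta$ is $O(\lambda^3)$. Thus

$$E_F/L^3=-\tfrac25\rho_0+(2\pi)^{-3}\int\zeta(k)\big(|k|^2-1+\lambda\Sigma(k)\big)dk+O(\lambda^3).$$

In the direction $y\in\mathbb S^2$, the ellipsoid has radius $1+d(y)+O(\lambda^2)$ with $d(y)=\lambda\,y\cdot Dy/(6\pi)$. Up to $O(\lambda^3)$, the radial integral is $\int_0^d(2s-2d)\,ds=-d^2$. Now use $\int_{\mathbb S^2}(y\cdot Dy)^2dy=\frac{8\pi}{15}\operatorname{tr}D^2$. ∎

### 4.3 Estimate of the Number of Close Pairs

Fock space is the tensor product of its low- and high-momentum parts. If $X$ is a combination of $T$ and operators $W(f)$, then $X^>$ is the compression of $X$ to the second factor, tensored with the identity. Inequalities between such operators therefore remain valid with the superscript $>$.

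**Lemma 4.4.** *For $r\ge\lambda$ we have $\lambda r^{-3}W(\mathbb 1_{|x|\le r})\le C\mathcal E$. Consequently*

$$W^>(\Phi)\le C\ell\,\mathcal E^>,\qquad\lambda W^>(|\varphi|)\le C\mathcal E^> .$$

*Proof.* Consider $m$ fermions in a cube of side $s:=\min\{2r,L\}$. Summing Neumann eigenvalues, as in [DL67], shows that their kinetic energy in the cube is at least $cs^{-2}(m-1)_+^{5/3}$.

Divide the cube into $m_0\le C(s/\lambda)^3$ cells of diameter at most $\theta\lambda$. If $m\le2m_0$, the kinetic bound is at least $c\lambda s^{-3}m(m-1)$. If $m>2m_0$, then at least $m^2/(4m_0)$ pairs lie in a common cell. In both cases, the part of $\mathcal E$ belonging to the cube is at least $c\lambda s^{-3}m(m-1)$.

Now integrate over all translates of the cube. The integral of the local energy is at most $s^3\mathcal E$, and the integral of $m(m-1)$ is at least $cs^6r^{-3}W(\mathbb 1_{|x|\le r})$. This proves the first claim. The other two follow by bounding $\Phi$ and $|\varphi|$ by dyadic sums of indicator functions of balls. ∎

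### 4.4 Estimate of the Long-Range Tail

**Lemma 4.5.** *For every state with at most $N$ particles,*

$$|\langle W(t)-W^>(t)\rangle|\le\tfrac\theta4\mathsf g+C\lambda^{1/4}(\mathsf g+\mathsf h)+C\lambda^2/\kappa .$$

*Proof.* Let $\varrho_p:=\sum_ka_{k-p}^*a_k=\varrho_p^>+\varrho_p'$, and put $\|\varrho\|_*^2:=L^{-6}\sum_{0<|p|\le2\lambda}\|\varrho_p\psi\|^2$. The operator $W(t)$ differs from $(2L^3)^{-1}\sum_p\hat t(p)\varrho_p^*\varrho_p$ by at most $C\lambda^4N$, and likewise with the superscript $>$. Hence

$$|\langle W(t)-W^>(t)\rangle|\le C\lambda\|\varrho'\|_*\big(\|\varrho'\|_*+\|\varrho^>\|_*\big)+C\lambda^4 .\tag{4.2}$$

Since $\mathbb 1_{|p|\le2\lambda}\le\hat\varphi$, Lemma 4.4 gives $\lambda\|\varrho^>\|_*^2\le C(\mathsf g+\lambda^4)$.

All momenta in $\varrho'_p$ satisfy $|Mk|\le2\kappa$. Let $\eta:=\lambda^{3/5}$. Cutting $|Mk|$ at $1-\eta$, $1+\eta$ and $\kappa$ divides these momenta into sets $I_1,\dots,I_4$. Then $\varrho'_p=\sum_{(i,j)\ne(4,4)}\varrho_p^{ij}$, where $\varrho_p^{ij}$ creates in $I_i$ and annihilates in $I_j$. For $p\ne0$ the two operators in $\varrho^{ij}_p$ anticommute. Plancherel's theorem, applied in either order, gives

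$$\|\varrho^{ij}\|_*^2\le\min\Big\{\frac{|I_i|}{L^3}\Big\langle\sum_{k\in I_j}a_k^*a_k\Big\rangle,\ \frac{|I_j|}{L^3}\Big\langle\sum_{k\in I_i}a_ka_k^*\Big\rangle\Big\}.$$

If $j\ge3$ or $i=1$, this is at most $C\kappa^3(\mathsf g+\mathsf h)/\eta$. Otherwise $|p|\le2\lambda$ forces both momenta into the shell $||Mk|-1|\le2\eta$. Restricting both sets to this shell gives the bound $C\eta^2$. Thus

$$\lambda\|\varrho'\|_*^2\le C\lambda^{2/5}\kappa^3(\mathsf g+\mathsf h)+C\lambda^{11/5}.$$

Insert this into (4.2) and apply Young's inequality to the mixed term. ∎

## 5 Many-Body Analysis

### 5.1 Removing the High Momenta

**Proposition 5.1.** *For every $N$-particle state of finite energy,*

$$\langle H-N\rangle\ge\langle H^<\rangle+\tfrac\theta4\mathsf g-C\lambda^{1/4}\mathsf h-C\lambda^2/\kappa .$$

*Proof.* We have $H\ge T+W(u+w+t)$. Assumption (A2), applied on the high-momentum factor of Fock space, gives

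$$T^>+W^>(u+w+t)\ge\theta\,\mathcal E^>-o(L^3).\tag{5.1}$$

The number of high-momentum particles per volume is at most $C\kappa^{-2}\mathsf g$, and the tail $t$ is covered by Lemma 4.5. It therefore suffices to prove

$$|\langle W(u+w)-W^<(w)-W^>(u+w)\rangle|\le\tfrac\theta4\mathsf g+C\lambda^{1/4}(\mathsf g+\mathsf h)+C\lambda^2/\kappa .\tag{5.2}$$

Write $a(y)a(x)=P^0+P^1+P^2$, where the index counts the momenta outside $\mathcal K$. Let $P^{00}$ be the part of $P^0$ in which both momenta satisfy $|Mk|\le2$. Define

$$(X,Y)_f:=L^{-3}\iint f_L(x-y)\langle X\psi,Y\psi\rangle\,dx\,dy .$$

The expectation in (5.2) is the real part of

$$\begin{aligned}&\tfrac12(P^0,P^0)_u+\tfrac12(P^1,P^1)_{u+w}+(P^1,P^2)_{u+w}+(P^1+P^2,P^0)_u\\&\quad+(P^1+P^2,P^0-P^{00})_w+(P^1+P^2,P^{00})_w .\end{aligned}\tag{5.3}$$

Since $P^0=(a^<(y)-a^<(x))\,a^<(x)$, we have

$$\|P^0\|\le C\kappa^4|x-y| .\tag{5.4}$$

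Each term of $P^1$ and of $P^0-P^{00}$ has one factor of norm at most $C\kappa^{3/2}$, while its other factor annihilates momenta with $|Mk|>2$. With (3.1) and Lemma 4.4, we get

$$(P^0,P^0)_{|u|}\le C\lambda^3\kappa^8,\qquad(P^2,P^2)_\Phi\le C\ell\,\mathsf g,$$

$$(P^1,P^1)_\Phi+(P^0-P^{00},P^0-P^{00})_\Phi\le C\lambda\ell\kappa^3(\mathsf g+\mathsf h).$$

By Cauchy–Schwarz, the first five terms in (5.3) are bounded by $C\lambda^{1/2}\ell\kappa^4(\mathsf g+\mathsf h+\lambda^2)$. This is admissible in (5.2).

In the last term, label the momenta so that the first created momentum lies outside $\mathcal K$. The term becomes $\sum_{k\notin\mathcal K}\langle a_k^*Y_k\rangle$, where

$$Y_k=L^{-3}\sum_{|Mk_1|,|Mk_2|\le2}\hat w(k-k_1)\big(1+\mathbb 1_{\mathcal K}(k_1+k_2-k)\big)a^*_{k_1+k_2-k}a_{k_2}a_{k_1}.$$

By antisymmetry in $k_1,k_2$, we may replace $\hat w(k-k_1)$ by $\hat w(k-k_1)-\hat w(k)$. This difference is $O(\lambda/|k|)$ by (3.1). Each of the three momenta in $Y_k$ ranges over at most $CL^3$ points, so Lemma 4.1 gives $\|Y_k\|\le C\lambda/|k|$. The last term is therefore bounded by

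$$C\sqrt{\mathsf g}\,\Big(L^{-3}\sum_{k\notin\mathcal K}\lambda^2|k|^{-4}\Big)^{1/2}\le\tfrac\theta4\mathsf g+C\lambda^2/\kappa .$$

This proves (5.2). ∎

### 5.2 Completing the Square

Let $\varepsilon=\lambda^{3/2}$. Define $Z_k:=S_k+R_k/e_k$ and

$$\mathcal S:=\sum_{k\in\mathcal K}e_k\big[(c_k+Z_k)^*(c_k+Z_k)+Z_kZ_k^*\big]\ge0 .$$

**Proposition 5.2.** *For every $N$-particle state of finite energy,*

$$\langle H-N\rangle\ge\frac{E_F-E_2}{L^3}+\frac12\langle\mathcal S\rangle+\frac\theta4\mathsf g-C\lambda^2/\kappa .$$

*Proof.* By (3.3) and the definition of $R_k$,

$$H_0+Q_4+Q_4^*+Q_{\rm r}=\mathcal S-\sum_{k\in\mathcal K}e_k\{Z_k^*,Z_k\}.$$

Since $Z_k\Omega=S_k\Omega$ and $Z_k^*\Omega=0$, the vacuum expectation of $\{Z_k^*,Z_k\}$ is $b_k$. Lemmas 4.1 and 4.2 and (3.2) give

$$L^{-3}\sum_{k\in\mathcal K}e_k\big|\langle\psi,\{Z_k^*,Z_k\}\psi\rangle-b_k\big|\le C\lambda^2\kappa^7\sqrt{\mathsf n}\le C\lambda^{1/2}\kappa^7(\lambda^2+\mathsf h).\tag{5.5}$$

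Also $\varepsilon\mathsf n\le C\lambda^{1/2}(\lambda^2+\mathsf h)$. By (4.1) and Lemma 4.3,

$$\langle H^<\rangle\ge L^{-3}(E_F-E_2)+\langle\mathcal S\rangle-C\lambda^{1/4}(\lambda^2+\mathsf h).$$

Finally, $\|Z_k\|\le C\lambda\kappa^3/e_k$ implies

$$\mathsf h\le2\langle\mathcal S\rangle+C\lambda^2\kappa^7 .\tag{5.6}$$

Combine these bounds with Proposition 5.1, and use $\lambda^{1/4}\kappa^7=\kappa^{-3}$. ∎

### 5.3 Duhamel Expansion of the Trial Energy

Now let $\varepsilon=\lambda^{1/2}$.

**Proposition 5.3.** *In the state $\psi_1$,*

$$\langle T+W(w+t)-N\rangle\le L^{-3}(E_F-E_2)+C\lambda^2/\kappa .$$

*Proof.* Take expectations in $\psi_s$, and put $\mathsf q:=\langle Q_4+Q_4^*\rangle$. By (3.3),

$$\partial_s\mathsf h=-\mathsf q,\qquad\partial_s\mathsf q=-2\operatorname{Re}\langle[Q_4^*,B]\rangle,\qquad\mathsf h|_{s=0}=\mathsf q|_{s=0}=0 .\tag{5.7}$$

Cauchy–Schwarz in (3.3), with $\|S_k\|\le C\lambda\kappa^3/e_k$, gives $|\mathsf q|\le C\lambda\kappa^{7/2}\sqrt{\mathsf h}$. Hence, for $0\le s\le1$,

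$$\mathsf h\le C\lambda^2\kappa^7,\qquad\mathsf n\le C\lambda^{3/2}\kappa^7 .\tag{5.8}$$

By Wick's theorem, $[Q_4^*,B]=\sum_{j=1}^4X_j$ with $X_j:=(Q_4^*B)_j$ and $X_4=E_2$. Marking one of the $j$ contractions shows that

$$jX_j=\sum_{k\in\mathcal K}(\tilde S_k^*S_k)_{j-1}.$$

Lemmas 4.1 and 4.2 therefore give $|\langle X_2\rangle|+|\langle X_3\rangle|\le C\lambda^2\kappa^7\sqrt{\mathsf n}$.

For $j=1$ we have $X_1=-\sum_kS_k\tilde S_k^*$. Up to indicator functions of $k$, the operator $\tilde S_k^*$ is a linear combination of four terms

$$L^{-3/2}\iint e^{ik\cdot x}w_L(x-y)A_1(x)A_2(y)A_3(y)\,dx\,dy,$$

with annihilation fields that do not depend on $k$. Plancherel's theorem in $k$ and Young's inequality give $L^{-3}\sum_k\|\tilde S_k^*\psi_s\|^2\le C\|w\|_1^2\kappa^6\mathsf n$. Since $L^{-3}\sum_k\|S_k\|^2\le C\lambda^2\kappa^7/\varepsilon$, we obtain

$$|\langle X_1\rangle|\le C\lambda^{5/2}\ell\kappa^{10}.$$

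Altogether $\langle[Q_4^*,B]\rangle=E_2/L^3+O(\lambda^2/\kappa)$. Integrating (5.7) yields, at $s=1$,

$$\mathsf h+\mathsf q=-E_2/L^3+O(\lambda^2/\kappa).$$

It remains to bound $Q_{\rm r}$. As $R_k\Omega=R_k^*\Omega=0$, we have $\|R_k\psi_1\|^2\le\langle\psi_1,\{R_k^*,R_k\}\psi_1\rangle\le C\lambda^2\kappa^6\sqrt{\mathsf n}$. With (5.8) this gives

$$|\langle Q_{\rm r}\rangle|\le C\sqrt{\mathsf h}\,\big(\lambda^2\kappa^7\sqrt{\mathsf n}\big)^{1/2}\le C\lambda^{19/8}\kappa^{35/4}\le C\lambda^2/\kappa .$$

The claim follows from (4.1), Lemma 4.3, and Lemma 4.5 with $\mathsf g=0$. ∎

### 5.4 Restoring the Core

The state $\psi_1$ may have infinite energy for the true potential. We delete the particles that come too close to another one and reinsert them elsewhere.

**Proposition 5.4.** *The ground state energy per volume of $H$ with $N$ particles is at most $\langle T+W(w+t)\rangle+C\lambda^3\kappa^8$, where the expectation is taken in $\psi_1$.*

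*Proof.* Raising $V$ raises the energy, so we may assume that $V=+\infty$ for $|x|<r_0$. Let $E(m)$ be the ground state energy of $m$ particles.

*Insertion.* We claim that

$$E(m+1)\le E(m)+C\lambda^{-2}\qquad(m<N).\tag{5.9}$$

For this step we return to the original units, in which the claimed cost is $C$. Let $\Psi$ be an $m$-particle ground state. Put $G_z:=f(\min_i|x_i-z|)$, where $f$ is Lipschitz, $0\le f\le1$, $f=0$ on $[0,2r_0]$, and $f=1$ on $[3r_0,\infty)$. Let $\phi$ be a smooth normalized radial function supported in $|x|<r_0$, and set $\Psi_z:=\phi(\cdot-z)\wedge G_z\Psi$. The supports are disjoint, so there are no exchange terms, and

$$\int\|\Psi_z\|^2dz\ge L^3-Cm\ge L^3/2 .$$

By the eigenvalue equation, $G_z\Psi$ has energy $E(m)\|G_z\Psi\|^2+\|(\nabla G_z)\Psi\|^2$. The last term has $z$-integral at most $Cm$. The new particle has kinetic energy $\|\nabla\phi\|^2$.

As a function of $z$, the interaction energy of the new particle is the convolution of $(V\mathbb 1_{|x|\ge r_0})_L$ with $\sum_i|\phi(\cdot-x_i)|^2$. The first factor has bounded Fourier coefficients. The second has $L^2$-norm at most $C\sqrt m$, since the $x_i$ are $r_0$-separated. The convolution thus has $L^1$-norm at most $C\sqrt{mL^3}$. Integrating the energy of $\Psi_z$ over $z$ proves (5.9).

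*Deletion.* In the scaled units, let $d_i$ be the distance from $x_i$ to its nearest neighbour. Let $\vartheta$ equal $\pi/2$ on $[0,r_0\lambda]$, vanish on $[2r_0\lambda,\infty)$, and be linear in between. For each set $J$ of particle labels put

$$\Theta_J:=\prod_{i\in J}\sin\vartheta(d_i)\prod_{i\notin J}\cos\vartheta(d_i).$$

With $J_0:=\{i:d_i\le2r_0\lambda\}$, we have $\Theta_J=0$ unless $J\subset J_0$, and

$$\sum_J\Theta_J^2=1,\qquad\sum_J|\nabla\Theta_J|^2=\sum_i|\nabla\vartheta(d_i)|^2\le C\lambda^{-2}|J_0| .$$

For fixed $(x_i)_{i\in J}$, the function $\Theta_J\psi_1$ is antisymmetric in the other variables and satisfies the hard-core condition. Use it as a trial state for $E(|F|-|J|)$, and apply (5.9) $N-|F|+|J|$ times. The IMS formula gives

$$\frac{E(N)}{L^3}\le\langle T\rangle+\sum_J\big\langle\Theta_J^2\,W_{J^c}(v+w+t)\big\rangle+C\lambda^{-2}\langle|J_0|\rangle+o(1),\tag{5.10}$$

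where $W_{J^c}$ contains only the pairs outside $J$.

By (5.4), the two- and three-particle densities of $\psi_1$ are at most $C\kappa^8|x_1-x_2|^2$ and $C\kappa^{11}|x_1-x_2|^2$, respectively. For $f\ge0$ let $\Gamma(f):=\sum_{i\in J_0}\sum_jf_L(x_i-x_j)$. Then

$$\langle|J_0|\rangle\le C\lambda^5\kappa^8,\qquad\langle\Gamma(f)\rangle\le C\lambda^5\kappa^8\big(\|f_L\|_\infty+\kappa^3\|f\|_1\big).$$

We treat the three parts of the potential in (5.10) in turn.

- For $|x|\ge r_0\lambda$ we have $|v(x)|\le C\lambda^4|x|^{-6}$. So $v$ contributes at most $C\lambda^3\kappa^8$.
- We have $|W_{J^c}(w)-W(w)|\le\Gamma(|w|)$, and $\langle\Gamma(|w|)\rangle\le C\lambda^3\kappa^8$.
- Cubic symmetry gives $t_L(0)=0$. Since $|\hat t|\le C\lambda\hat\varphi$, Cauchy–Schwarz in Fourier space yields
$$|W_{J^c}(t)-W(t)|\le C\lambda\,\Gamma(|\varphi|)^{1/2}\Big(\sum_{i,j}|\varphi|_L(x_i-x_j)\Big)^{1/2}.$$
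The expectation per volume of the right side is at most $C\lambda^{7/2}\kappa^{17/2}$.

All these errors are $O(\lambda^3\kappa^8)$. ∎

### 5.5 Proof of the Main Theorem

*The energy.* Antisymmetrizing the kernel of $B$ gives

$$E_2=\frac1{4L^6}{\sum}^*\frac{\big(\hat w(k_3-k_1)-\hat w(k_3-k_2)\big)^2}{e_{k_1}+e_{k_2}+e_{k_3}+e_{k_4}} .$$

For fixed $\lambda$ this is a Riemann sum of a continuous function over a bounded region. The substitution $k_j\mapsto M^{-1}k_j$ gives

$$\lim_{L\to\infty}\frac{E_2}{L^3}=\frac{\lambda^2}{4(2\pi)^9}\int_{\mathcal D}\frac{\mathcal A_\lambda^2}{\Delta+4\varepsilon},$$

where

$$\mathcal A_\lambda:=\lambda^{-1}\big[\hat w(M^{-1}(k_3-k_1))-\hat w(M^{-1}(k_3-k_2))\big]\mathbb 1_{|k_3|,|k_4|\le\kappa}.$$

By Lemmas A.1 and A.2, for both values of $\varepsilon$,

$$\frac{E_2}{L^3}=\frac{17+16\log2+4\pi^2}{8400\pi^4}\,\lambda^2\operatorname{tr}D^2+O(\lambda^2/\kappa).$$

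Propositions 5.2–5.4 and Lemma 4.3 now show that the scaled ground state energy per volume is

$$\frac35\rho_0-\Big(\frac1{540\pi^4}+\frac{17+16\log2+4\pi^2}{8400\pi^4}\Big)\lambda^2\operatorname{tr}D^2+O(\lambda^2/\kappa).$$

Multiplying by $\lambda^2/\rho_0$ gives (2.2).

*The momentum distribution.* Let $\psi$ be a ground state, and let $\varepsilon=\lambda^{3/2}$. The upper bound and Proposition 5.2 imply

$$\langle\mathcal S\rangle+\mathsf g\le C\lambda^2/\kappa .$$

Write $\|Z_k\psi\|^2=\langle\psi,\{Z_k^*,Z_k\}\psi\rangle-\|Z_k^*\psi\|^2$. The last term is controlled by $\mathcal S$, so (5.5) and (5.6) give

$$L^{-3}\sum_{k\in\mathcal K}e_k\big|\|Z_k\psi\|^2-b_k\big|\le C\lambda^2/\kappa .$$

In particular $L^{-3}\sum_ke_k\|Z_k\psi\|^2\le C\lambda^2$. Writing $c_k=(c_k+Z_k)-Z_k$ and using Cauchy–Schwarz, we find

$$L^{-3}\sum_{k\in\mathcal K}e_k\big|\|c_k\psi\|^2-b_k\big|\le C\lambda^2\kappa^{-1/2}.$$

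Here $\|c_k\psi\|^2$ is the occupation of $k$ if $k\notin F$, and one minus the occupation of $-k$ if $k\in F$. The occupations outside $\mathcal K$, weighted with $\omega(k)$, sum to at most $C\mathsf g$ per volume.

As $L\to\infty$, the even function $b_k$ converges boundedly and almost everywhere to $\lambda^2|\beta_\lambda(Mk)|$. Here $\beta_\lambda$ is given by (2.1) with $\mathcal A_\lambda^2/(\Delta+4\varepsilon)^2$ in place of $\mathcal A^2/\Delta^2$. Since $||k_j|^2-1|\le\Delta$ on $\mathcal D$, Lemma A.1 with $j=2$ gives

$$\int\big||\xi|^2-1\big|\,|\beta_\lambda(\xi)-\beta(\xi)|\,d\xi\le C/\kappa .$$

Together these bounds prove (2.3). ∎

## Appendix A: The Second-Order Integrals

**Lemma A.1.** *We have $\int_{\mathcal D}\Delta^{-2}<\infty$. For $j=1,2$ and $0<\varepsilon\le\lambda^{1/2}$,*

$$\int_{\mathcal D}\left|\frac{\mathcal A_\lambda^2\,\Delta^{j-1}}{(\Delta+4\varepsilon)^j}-\frac{\mathcal A^2}\Delta\right|\le\frac C\kappa .$$

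*Proof.* On $\mathcal D$ we have $\Delta=\sum_{i=1}^4||k_i|^2-1|$. Thus $\Delta^{-2}\le\prod_{i=1}^3||k_i|^2-1|^{-2/3}$, which is locally integrable. For large $k_3$ we have $\Delta^{-2}\le C|k_3|^{-4}$. This proves the first claim, which is also contained in [BGLL26, Lemma A.1].

Setting $\varepsilon=0$ therefore costs at most $C\varepsilon\int_{\mathcal D}\Delta^{-2}$. Where $\max\{|k_3|,|k_4|\}>\kappa$, we have $\mathcal A_\lambda=0$ and $|\mathcal A|\le C/|k_3|$. This region contributes at most $C/\kappa$.

The remaining region has volume at most $C\kappa^3$. There $|\mathcal A_\lambda^2-\mathcal A^2|\le C\lambda$, except on a set of volume at most $C\lambda^3$ on which $k_3$ is within $4\lambda$ of $k_1$ or $k_2$. On that set the difference is bounded. By Cauchy–Schwarz, the region contributes at most $C\lambda\kappa^{3/2}+C\lambda^{3/2}$. ∎

**Lemma A.2.** *We have*

$$\int_{\mathcal D}\frac{\mathcal A^2}\Delta=\frac{128\pi^5}{525}\,(17+16\log2+4\pi^2)\operatorname{tr}D^2 .$$

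Related integrals occur for iterated pion exchange in nuclear matter [KFW02].

*Proof.* Put $q:=k_3-k_1$ and $q':=k_3-k_2$. Then $\Delta=2q\cdot q'$ and $\mathcal A=4\pi\operatorname{tr}(DP)$, where $P$ is the difference of the orthogonal projections onto $q$ and $q'$.

The integral does not change if $D$ is rotated. Traceless symmetric matrices form an irreducible representation of dimension five, so the rotational average of $(\operatorname{tr}DP)^2$ is $\frac15\operatorname{tr}D^2\operatorname{tr}P^2$. Therefore

$$\int_{\mathcal D}\frac{\mathcal A^2}\Delta=\frac{16\pi^2}5\operatorname{tr}D^2\int_{\mathcal D}\Big(\frac1{q\cdot q'}-\frac{q\cdot q'}{|q|^2|q'|^2}\Big)=\frac{16\pi^2}5\operatorname{tr}D^2\;(\mathcal I_1-\mathcal I_2).$$

Here, with $\tau:=\frac12(|q|^{-2}+|q'|^{-2})$ and integration over $\mathcal B\times\mathcal B\times\mathbb R^3$,

$$\mathcal I_1:=\int\Big(\frac{\mathbb 1_{\mathcal D}}{q\cdot q'}-\tau\Big),\qquad\mathcal I_2:=\int\Big(\mathbb 1_{\mathcal D}\frac{q\cdot q'}{|q|^2|q'|^2}-\tau\Big).$$

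Both integrals converge absolutely.

*The first integral.* We use the known value of the Huang–Yang integral ([GHNS24]; see also [GHNS25, Sec. 1]):

$$\int_{\mathbb R^3}dq\int_{\mathcal B^2}dk_1dk_2\,\Big(\frac1{2|q|^2}-\frac{\mathbb 1_{\mathcal D}}\Delta\Big)=\frac{32\pi^3}{105}(11-2\log2).$$

As $R\to\infty$, the integral $\int_{|q|<R}(|q'|^{-2}-|q|^{-2})\,dq$ tends to zero uniformly in $k_1,k_2\in\mathcal B$. Hence $\mathcal I_1=-\frac{64\pi^3}{105}(11-2\log2)$.

*The second integral.* Expand $\mathbb 1_{\mathcal D}=(1-\mathbb 1_{\mathcal B}(k_3))(1-\mathbb 1_{\mathcal B}(k_4))$. The term with both indicators vanishes, since exchanging $(k_1,k_2)$ with $(k_3,k_4)$ changes its sign. The term without indicators, together with $-\tau$, equals

$$-\int\frac{|k_1-k_2|^2}{2|q|^2|q'|^2}=-\frac{\pi^3}2\int_{\mathcal B^2}|k_1-k_2|=-\frac{32\pi^5}{35}.$$

The other two terms are equal. Their sum is $-2\int_{\mathcal B}|G|^2$, where

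$$G(k):=\int_{\mathcal B}\frac{k-k_1}{|k-k_1|^2}\,dk_1=-\int_{\mathbb S^2}y\log|k-y|\,dy .$$

With $x=|k|$ and $l(x)=\log\frac{1+x}{1-x}$, the angular integration gives

$$|G(k)|=\frac\pi{2x}\Big(1+x^2-\frac{(1-x^2)^2}{2x}\,l(x)\Big).$$

Starting from $\int_0^1l/x=\pi^2/4$ and $\int_0^1l/(1+x)=\pi^2/12$, integration by parts yields

$$\int_0^1x^ml=1,\ \tfrac23,\ \tfrac{23}{45}\qquad(m=1,3,5),$$

$$\int_0^1x^ml^2=\tfrac{2\pi^2}3,\ \tfrac{\pi^2}3,\ \tfrac{\pi^2}9+\tfrac43,\ \tfrac{\pi^2}{15}+\tfrac43,\ \tfrac{\pi^2}{21}+\tfrac{56}{45}\qquad(m=-2,0,2,4,6).$$

Expanding the square gives $\int_{\mathcal B}|G|^2=\pi^3(4-\frac{32\pi^2}{105})$, so $\mathcal I_2=-8\pi^3-\frac{32\pi^5}{105}$. Thus $\mathcal I_1-\mathcal I_2=\frac{8\pi^3}{105}(17+16\log2+4\pi^2)$. ∎

## Appendix B: A Criterion for the Absence of Binding

Here we use the original units.

**Proposition B.1.** *There is a universal $c>0$ with the following property. Suppose that $V$ satisfies (A1), and that for some $v_1,r_1>0$*

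$$V\ge v_1\mathbb 1_{|x|<r_1}+K\mathbb 1_{|x|\ge r_1},\qquad\|D\|\le c\min\{r_1,v_1r_1^3\}.$$

*Then (A2) holds.*

For hard spheres take $r_1=r_0$. For $V=C_6|x|^{-6}+K$ take $r_1=C_6^{1/4}$ and $v_1=1/(2r_1^2)$.

*Proof.* We use Onsager's smearing argument [Ons39]. All constants in this proof are universal. Let $\sigma$ be the uniform probability density on the ball of radius $r_1/2$. The function $\tilde K:=K*\sigma*\sigma$ is bounded by $C\|D\|r_1^{-3}$. It equals $K$ for $|x|\ge r_1$, since $K$ is harmonic away from the origin. For small $c$ and $\theta$ we therefore have

$$V^\theta\ge\tfrac14v_1\mathbb 1_{|x|<r_1}+\tilde K .\tag{B.1}$$

Let $d_i$ again be the nearest-neighbour distance. Let $\sigma_i$ be the uniform probability density on the ball around $x_i$ of radius $s_i:=\frac12\max\{r_1,\min\{d_i,L/4\}\}$. The periodic distribution $K_L$ with Fourier coefficients $\hat K$ is harmonic away from $L\mathbb Z^3$. For $i\ne j$,

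$$\tilde K_L(x_i-x_j)=\int\sigma_i\,(K_L*\sigma_j).$$

Indeed, if $|x_i-x_j|<r_1$, both radii equal $r_1/2$. Otherwise the two balls are disjoint, and both sides equal $K_L(x_i-x_j)$ by the mean value property. Since $|\hat K|\le4\pi\|D\|$,

$$W(\tilde K)\ge-C\|D\|\Big(\Big\|\sum_i\sigma_i\Big\|_2^2+\sum_i\|\sigma_i\|_2^2\Big)\ge-C\|D\|\Big(r_1^{-3}W(\mathbb 1_{|x|<r_1})+\sum_is_i^{-3}\Big).$$

Integrating the Neumann bound from the proof of Lemma 4.4 over all cubes of side $2r\le L$ gives $\#\{i:d_i\le r\}\le Cr^2T$. At most $C$ particles have $d_i\ge L/4$. A dyadic sum therefore yields $\sum_is_i^{-3}\le CT/r_1+CL^{-3}$.

Together with (B.1), this gives $(1-\theta)T+W(V^\theta)\ge-C\|D\|L^{-3}$ for small $c$ and $\theta$. ∎
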